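\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\cro}{\operatorname{cr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Face numbers of cubical complexes embedded in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove inequalities of Gr\"unbaum--Kalai--Sarkaria type for cell complexes which need not be simplicial. If a $k$-dimensional cubical complex embeds topologically in $\R^{2k}$, then the number of its $k$-cells is at most a constant times the number of its $(k-1)$-cells. The same holds for all complexes made of simple polytopes with a bounded number of vertices. For subcomplexes of a cube we find the best constant, which is $(k+3)/2$. For simplicial complexes we obtain the constant $k+2$ without assuming that the embedding is piecewise linear. The proofs use stresses and a filtration resembling that by linear degree in the theory of serendipity finite elements.
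\end{abstract}

\maketitle

\section{Introduction}
In this paper we bound the number $f_k$ of $k$-cells of a $k$-dimensional complex that embeds in $\R^{2k}$ by a multiple of the number $f_{k-1}$ of its $(k-1)$-cells. The cells are polytopes, any two of them meet in a common face or not at all, and the embedding is only assumed to be continuous. We show in Theorem~\ref{simple} that, if $k\ge2$ and the cells are simple polytopes with at most $m$ vertices, then
\begin{equation}\label{i1}
f_k\le m\,4^m f_{k-1}.
\end{equation}
This covers every cubical complex and, for $k=2$, every complex of polygons with at most $m$ sides. For subcomplexes of a cube of arbitrary dimension, Theorem~\ref{cube} gives
\begin{equation}\label{i2}
f_k\le \frac{k+3}{2}\,f_{k-1},
\end{equation}
and this constant is optimal for every $k$. For simplicial complexes, Theorem~\ref{simplicial} gives
\begin{equation}\label{i3}
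f_k\le (k+2)f_{k-1}.
\end{equation}
The constants for small $k$ are listed in Table~\ref{consts}.

\begin{table}[ht]
\caption{Upper bounds for $f_k/f_{k-1}$ in $\R^{2k}$.}\label{consts}
\begin{tabular}{l|rrrr}
 & $k=1$ & $k=2$ & $k=3$ & $k=4$\\
\hline
subcomplexes of a cube & $2$ & $5/2$ & $3$ & $7/2$\\
simplicial complexes & $3$ & $4$ & $5$ & $6$\\
cubical complexes & $3$ & $2^{10}$ & $2^{19}$ & $2^{36}$
\end{tabular}
\end{table}

By Euler's formula, a planar graph has at most three times as many edges as vertices. The search for an analogue in higher dimensions goes back to Gr\"unbaum \cite{grunbaum}, and \eqref{i3} became known as the Gr\"unbaum--Kalai--Sarkaria conjecture; see \cite{shifting}. For a long time no linear bound was known, with any constant. Adiprasito \cite{adiprasito} proved \eqref{i3} for piecewise linear embeddings of simplicial complexes, as a consequence of a Lefschetz theorem for spheres. Papadakis and Petrotou \cite{pp} then found a proof of the Lefschetz property in characteristic two, based on the anisotropy of a quadratic form. It was developed further in \cite{app,kx}.

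In \cite{kalai}, Kalai states the conjecture for topological embeddings, singles out its weak form with an unspecified constant, and proposes that it extends to polyhedral complexes. The simplicial theorem gives no information on this extension, because triangulating a cell creates $(k-1)$-faces which belong to that cell alone. For example, cutting each square of a two-dimensional cubical complex along a diagonal only yields $2f_2\le4(f_1+f_2)$. As far as we know, no linear bound was available for cubical complexes for any $k\ge2$.

Inequality \eqref{i1} settles the weak form of the polyhedral conjecture for cubical complexes, and more generally for simple cells of bounded size. Inequality \eqref{i2} settles the strong form for subcomplexes of a cube, with a smaller constant. We do not prove the polyhedral conjecture in full. Our argument does not apply to cells which are not simple, and the constant in \eqref{i1} depends on $m$ and is presumably far from optimal.

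Our method has a point in common with the construction of finite element differential forms on cubes by Arnold and Awanou \cite{aa}. They measure a form monomial by its \emph{linear degree}, which ignores the variables that occur in its alternator, and they study how the Koszul differential interacts with this degree. We use a similar degree with multilinear coefficients in characteristic two. In this setting the forms of linear degree zero whose boundary vanishes give rise to stresses on the vertex links. These carry a nondegenerate bilinear form, while an embedding forces that form to vanish on a large subspace. Comparing dimensions gives the inequalities. We describe the outcome in the first interesting case, that of two-dimensional complexes in $\R^4$.

\emph{Subcomplexes of a cube.} We work in an algebra of dimension $16$. Each square receives the elements of linear degree zero, a space of dimension $4$, and each edge those of linear degree at most one, a space of dimension $8$. The result is $2f_2\le5f_1$.

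\emph{Polygonal complexes.} Here the edges cannot be assigned directions consistently. We color the vertices at random instead, and use the linear degree to compare the colorings of each link with its stresses. For triangles and quadrilaterals the result is $f_2\le1024f_1$.

\emph{Simplicial complexes.} We obtain $f_2\le4f_1$ for every topological embedding in $\R^4$. For $k\ge3$, a complex which embeds topologically in $\R^{2k}$ also embeds piecewise linearly, so \eqref{i3} follows from \cite{adiprasito}. That reduction uses the completeness of van Kampen's obstruction, which fails for $k=2$ \cite{fkt}. We know of no earlier proof in this case.

Several other ingredients have a history. Stresses with exterior coefficients come from \cite{lee,tww}. Proposition~\ref{aniso} is modelled on the anisotropy theorem of \cite{pp}. Its proof uses the differential operators of that paper and a decomposition into elementary pieces like the one in \cite{kx}. Cycles which meet at a single vertex were used by Skopenkov \cite{skopenkov} to show that certain products of graphs do not embed. Ranks of crossing matrices appear in \cite{fk,pt}, and a comparison of induced subcomplexes with generic linear forms appears in \cite{murai}. We use no Lefschetz theorem, and the proofs of the three inequalities are self-contained.

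The rest of the paper has three sections. Section~2 recalls van Kampen's lemma and introduces the Koszul differential, the linear degree, and stresses. In Section~3 we derive three properties of stresses and crossings, and from them the inequalities. These rest on the anisotropy of a quadratic form on stresses, which is proved in Section~4.

\section{Notation and preliminaries}
By a \emph{complex} we mean a finite regular cell complex whose closed cells are combinatorially convex polytopes, and in which the intersection of two cells is empty or a face of both. It is \emph{simple} if all its cells are simple polytopes. Throughout, $K$ is a complex of dimension $k\ge1$, and $|F|$ is the number of vertices of the cell $F$. We call $K$ \emph{embeddable} if some continuous map $K\to\R^{2k}$ takes disjoint cells to disjoint sets. Every topological embedding is such a map. All our fields have characteristic two, so no orientations are needed.

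Let $K$ be simple and let $v$ be a vertex. We write $E_v$ for the set of edges at $v$. For a cell $F$ containing $v$, we write $\sigma_v(F)\subset E_v$ for the set of edges of $F$ at $v$. This set has $\dim F$ elements, and $\sigma_v(F\cap F')=\sigma_v(F)\cap\sigma_v(F')$. Hence $\sigma_v(F)$ determines $F$, and
\begin{equation}\label{meet}
F\cap F'=\{v\}\iff \sigma_v(F)\cap\sigma_v(F')=\emptyset .
\end{equation}
We denote by $L_v$ the family of the sets $\sigma_v(F)$ for the $k$-cells $F$ containing $v$.

A map $g:K\to\R^{2k}$ is \emph{generic} if it is linear on the simplices of a triangulation subdividing $K$, and any $2k+1$ vertices of the triangulation have affinely independent images. The images of two disjoint $k$-simplices are then either disjoint, or cross transversally at one point interior to both. For $k$-cells $F$ and $F'$, let $\cro_g(F,F')\in\F_2$ be the parity of the number of pairs of disjoint $k$-simplices $s\subset F$, $s'\subset F'$ whose images cross. This is symmetric in $F$ and $F'$. The following lemma is due to van Kampen \cite{vk}.

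\begin{lemma}\label{vk}
Let $K$ be embeddable and $g$ generic. Then there are elements $\mu(G,F')\in\F_2$, indexed by the $(k-1)$-cells $G$ and the $k$-cells $F'$, such that $\nu(F,F'):=\sum_{G\subset F}\mu(G,F')$ satisfies
$$
\cro_g(F,F')=\nu(F,F')+\nu(F',F)\quad\text{whenever } F\cap F'=\emptyset .
$$
\end{lemma}
\begin{proof}
By approximation, some generic map $g_1$ takes disjoint cells to disjoint sets. Join $g_0=g$ to $g_1$ by a piecewise linear homotopy $g_t$ in general position. If $G$ and $F'$ are disjoint, let $\mu(G,F')$ be the parity of the number of $(x,y,t)\in G\times F'\times[0,1]$ with $g_t(x)=g_t(y)$. Otherwise let it be $0$. For disjoint $k$-cells $F$ and $F'$, the solutions of this equation in $F\times F'\times[0,1]$ form a $1$-chain. Its boundary points are the solutions with $t=0$, with $x\in\partial F$, or with $y\in\partial F'$, and their total number is even.
\end{proof}

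For subsets $\sigma$, $\sigma'$ of an ordered set, each with $r$ elements listed in increasing order, we write $\sigma\prec\sigma'$ if
$$
\sigma_1<\sigma'_1<\sigma_2<\sigma'_2<\dots<\sigma_r<\sigma'_r .
$$
We say that they \emph{interlace} if $\sigma\prec\sigma'$ or $\sigma'\prec\sigma$. We shall use the following property of divided differences. For real $t_1<\dots<t_n$, the numbers $c_i=\prod_{j\ne i}(t_i-t_j)^{-1}$ alternate in sign, $c_n>0$, and
\begin{equation}\label{divdiff}
\sum_i c_it_i^l=0\quad(0\le l<n-1),\qquad \sum_ic_it_i^{n-1}=1 .
\end{equation}

We now turn to the algebra. Fix $r\ge1$ and a finite ordered set $E$. Let $\K$ be the field of rational functions over $\F_2$ in indeterminates $\theta_{i,j}$, for $i\in E$ and $1\le j\le2r$, and let
$$
\Lambda=\K[y_1,\dots,y_{2r}]/(y_1^2,\dots,y_{2r}^2),\qquad \theta_i=\sum_j\theta_{i,j}y_j .
$$
Every linear form has square zero, so $\Lambda$ is an exterior algebra. The multilinear monomials in any basis of the linear forms are a basis of $\Lambda$. Any $2r$ or fewer of the $\theta_i$ are linearly independent. We set $\theta_\sigma=\prod_{i\in\sigma}\theta_i$, and we write $\langle p\rangle$ for the coefficient of $y_1\cdots y_{2r}$ in $p\in\Lambda$. For $r$-sets $\sigma$ and $\sigma'$, the determinant
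$$
[\sigma,\sigma']:=\langle\theta_\sigma\theta_{\sigma'}\rangle
$$
is symmetric in its arguments and vanishes when they intersect.

Consider forms $\omega=\sum_\sigma\omega_\sigma\,dx_\sigma$, where $\sigma\subset E$ and $\omega_\sigma\in\Lambda$. Substituting $\theta_i$ for $x_i$ in the Koszul differential, we get
$$
\kappa\omega=\sum_\tau\Bigl(\sum_{i\notin\tau}\theta_i\,\omega_{\tau+i}\Bigr)dx_\tau ,
$$
where $\tau+i=\tau\cup\{i\}$. Given $\tau$ with at most $2r$ elements, extend the $\theta_i$, $i\in\tau$, to a basis of the linear forms. As in \cite{aa}, the \emph{linear degree} of $p\,dx_\tau$, for a monomial $p$ in this basis, is the number of factors of $p$ other than the $\theta_i$, $i\in\tau$. In \cite{aa} this degree is bounded from below, whereas we bound it from above. Let $A_\tau^l$ be the span of the monomials $p$ for which it is at most $l$. This space does not depend on the extension, and $A^0_\tau$ is the subalgebra generated by the $\theta_i$, $i\in\tau$.

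A \emph{stress} is an $r$-form $\omega$ with coefficients in $\K$ such that $\kappa\omega$ has linear degree zero. This means that the coefficient of each $dx_\tau$ in $\kappa\omega$ lies in $A^0_\tau$. Since that coefficient is a linear form, an equivalent condition is
\begin{equation}\label{stress}
\sum_{i\notin\tau}\omega_{\tau+i}\,\theta_{\tau+i}=0\quad\text{for all $(r-1)$-sets }\tau .
\end{equation}
For a family $L$ of $r$-sets, let $S(L)$ be the space of stresses supported on $L$, and let $L'$ be the family of $(r-1)$-sets contained in members of $L$. Each equation \eqref{stress} takes place in a space of dimension $r+1$, so
\begin{equation}\label{dimS}
\dim S(L)\ge \#L-(r+1)\,\#L' .
\end{equation}
If $\#E\le2r$, then the $\theta_i$ are independent and there is no nonzero stress.

Next we attach these spaces to the faces of a cube. Let $E=\{1,\dots,N\}$, and identify the vertices of the cube $I^N$ with the subsets of $E$. For a vertex $v$ set
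$$
\gamma_v=\prod_{i\in v}(1+\theta_i).
$$
Then $\gamma_v^2=1$, and $\gamma_v\gamma_w=\gamma_{v\triangle w}$, where $\triangle$ is the symmetric difference. Let $G$ be a face of dimension $j<2r$, with set of directions $\tau$. We define
$$
U_G^l=\gamma_wA_\tau^l,\quad w\text{ a vertex of }G .
$$
The choice of $w$ is immaterial, since $\gamma_v\gamma_w$ is a unit of $A^0_\tau$ when $v,w\in G$. We have $\dim U_G^0=2^j$. Moreover,
\begin{equation}\label{incl}
U_F^0\subset U_G^1\quad\text{if $G$ is a facet of $F$},
\end{equation}
because $A^0_{\tau+i}\subset A^1_\tau$. The next lemma shows that the part of highest linear degree splits into one piece for each vertex.

\begin{lemma}\label{corners}
For $l\in\{0,1\}$, $p\in U^l_G$, and a vertex $w$ of $G$, let $\pi^l_wp$ be the homogeneous part of $\gamma_wp$ of degree $j+l$.
\begin{enumerate}
\item The map $p\mapsto(\pi^0_wp)_{w\in G}$ is an isomorphism from $U_G^0$ onto $\bigoplus_{w\in G}\K\theta_\tau$.
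\item The kernel of the map $p\mapsto(\pi^1_wp)_{w\in G}$ on $U_G^1$ is $U_G^0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The part of highest degree of $\gamma_v\gamma_w$ is $\theta_{v\triangle w}$. Therefore the $\gamma_v$, $v\in G$, are a basis of $U_G^0$. Also, $\gamma_v\gamma_w$ has degree $j$ only when $v$ is the vertex $w^*$ opposite to $w$ in $G$. Fix a complement to the span of the $\theta_i$, $i\in\tau$, in the space of linear forms. Each $p\in U_G^l$ is uniquely a sum $\sum_{v\in G}\gamma_v(a_v+\xi_v)$, with $a_v\in\K$ and $\xi_v$ in the complement, where $\xi_v=0$ if $l=0$. For $l=0$ we get $\pi^0_wp=a_{w^*}\theta_\tau$, and for $l=1$ we get $\pi^1_wp=\xi_{w^*}\theta_\tau$. Both statements follow.
\end{proof}

Finally, we record that passing to leading terms does not increase rank.

\begin{lemma}\label{leading}
Let $T=\bar T+T'$ be a linear map between finite-dimensional graded spaces, where $\bar T$ is homogeneous of degree $s$. If the homogeneous components of $T'$ all have degree less than $s$, or all have degree greater than $s$, then $\rank T\ge\rank\bar T$.
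\end{lemma}
\begin{proof}
Choose homogeneous elements whose images under $\bar T$ form a basis of its range. These images are the parts of highest, respectively lowest, degree of the images under $T$. Hence the latter are independent as well.
\end{proof}

\section{Face numbers of embeddable complexes}
In this section we establish three properties, Theorems~\ref{rankprop} to~\ref{crossprop}, and then use them to bound the face numbers. The starting point is the quadratic form
$$
Q(\omega)=\sum_{\sigma\prec\sigma'}[\sigma,\sigma']\,\omega_\sigma\omega_{\sigma'} .
$$

\begin{prop}\label{aniso}
If $\omega$ is a nonzero stress, then $Q(\omega)\ne0$.
\end{prop}

The proof is given in Section~\ref{proofaniso}, and we take the proposition for granted until then.

Let $L$ be a family of $r$-subsets of $E$. A \emph{diagram} for $L$ is a matrix $\lambda$ over $\F_2$, with rows and columns indexed by $L$, such that for disjoint $\sigma,\sigma'\in L$
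$$
\lambda(\sigma,\sigma')+\lambda(\sigma',\sigma)=1\iff\text{$\sigma$ and $\sigma'$ interlace}.
$$
To a diagram we associate the bilinear form
$$
M_\lambda(\omega,\omega')=\sum_{\sigma,\sigma'\in L}\lambda(\sigma,\sigma')\,[\sigma,\sigma']\,\omega_\sigma\omega'_{\sigma'} .
$$

\begin{thm}[Rank property]\label{rankprop}
For every diagram $\lambda$, the form $M_\lambda$ is nondegenerate on $S(L)$.
\end{thm}
\begin{proof}
Only disjoint pairs contribute to $M_\lambda(\omega,\omega)$. Combining the terms for $(\sigma,\sigma')$ and $(\sigma',\sigma)$ gives $M_\lambda(\omega,\omega)=Q(\omega)$. Now apply Proposition~\ref{aniso}.
\end{proof}

The second property converts this into a statement in which the $\theta_i$ do not appear. For $W\subset E$, let $\lambda[W]$ be the submatrix of $\lambda$ formed by the rows $\sigma\subset W$ and the columns $\sigma'\subset E\setminus W$.

\begin{thm}[Splitting property]\label{splitprop}
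For every diagram $\lambda$, the average of $\rank\lambda[W]$ over all subsets $W$ of $E$ is at least $4^{-r}\dim S(L)$.
\end{thm}
\begin{proof}
Let $N=\#E$. We may assume that $N>2r$, since otherwise $S(L)=0$. Let $\mathcal Q$ be the algebra of $\K$-valued functions on $\{0,1\}^E$. Its basis of multilinear monomials $x_\alpha=\prod_{i\in\alpha}x_i$ makes it a graded vector space. Define an operator $T$ on $\mathcal Q^L$ by
$$
(T\varphi)_\sigma=\sum_{\sigma'\in L}\lambda(\sigma,\sigma')\,x_\sigma\prod_{i\in\sigma'}(1+x_i)\;\varphi_{\sigma'} .
$$
It acts separately at each point of $\{0,1\}^E$. At the indicator vector of $W$ it is the matrix $\lambda[W]$, bordered by zeros. Thus
\begin{equation}\label{rankT}
\rank T=\sum_W\rank\lambda[W].
\end{equation}

Since $x_i^2=x_i$ in $\mathcal Q$, the operator $T$ raises degrees by at most $2r$. Its component $\bar T$ of degree $2r$ is obtained by discarding every product in which a variable is repeated. In other words, $\bar T$ is the matrix with entries $\lambda(\sigma,\sigma')x_\sigma x_{\sigma'}$ over the exterior algebra $\K[x]/(x_i^2:i\in E)$. By Lemma~\ref{leading}, $\rank T\ge\rank\bar T$.

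The linear map $x_i\mapsto\theta_i$ is onto the linear forms of $\Lambda$. Lift $y_1,\dots,y_{2r}$ to linear forms in the $x_i$, and complete them to a basis by a basis $z_1,\dots,z_{N-2r}$ of the kernel. Then $x_i$ is the sum of $\theta_i$ and a linear form in the $z_j$. We now grade the exterior algebra by linear degree, ignoring the variables $y_j$ and counting only the $z_j$. The operator $\bar T$ does not lower this degree. Its component of degree zero has the entries
$$
\lambda(\sigma,\sigma')\,\theta_\sigma\theta_{\sigma'}=\lambda(\sigma,\sigma')\,[\sigma,\sigma']\;y_1\cdots y_{2r}.
$$
Multiplication by $y_1\cdots y_{2r}$ has rank $2^{N-2r}$, so this component has rank $2^{N-2r}\rank M_\lambda$. By Lemma~\ref{leading} and Theorem~\ref{rankprop},
$$
\rank\bar T\ge2^{N-2r}\dim S(L).
$$
Together with \eqref{rankT}, this proves the theorem.
\end{proof}

The third property shows that an embedding produces diagrams for all the links, and that these fit together.

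\begin{thm}[Crossing property]\label{crossprop}
Let $K$ be simple and embeddable, and order each set $E_v$ in any way. Then there is a matrix $B$ over $\F_2$, with rows and columns indexed by the $k$-cells, such that:
\begin{enumerate}
\item $B(F,F')=0$ if $F\cap F'=\emptyset$.
\item $B(z,z')=0$ for all $k$-cycles $z$ and $z'$.
\item For each vertex $v$, the matrix $\lambda_v(\sigma_v(F),\sigma_v(F')):=B(F,F')$ is a diagram for $L_v$.
\end{enumerate}
\end{thm}
\begin{proof}
For each vertex $v$ and each $e\in E_v$, mark a point $m_{v,e}$ on $e$ close to $v$. For a cell $F$ containing $v$, the simplex with vertices $v$ and $m_{v,e}$, $e\in\sigma_v(F)$, is the \emph{corner} of $F$ at $v$. Cut off all corners. In order of increasing dimension, triangulate what remains of each cell by coning its boundary from an interior point. In the resulting triangulation of $K$, the corner is the only $k$-simplex of a $k$-cell $F$ that contains $v$.

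Choose real numbers $t_e$, $e\in E_v$, which increase with $e$. Let $g$ be a generic map, linear on this triangulation, such that each vector $p_e=g(m_{v,e})-g(v)$ is close to $(1,t_e,\dots,t_e^{2k-1})$. Let $u$ be a generic vector close to $(0,\dots,0,1)$, and let $\varepsilon>0$ be small. Define $B_0(F,F')$ as the parity of the number of pairs of $k$-simplices $s\subset F$, $s'\subset F'$ for which $g(s)$ meets $g(s')+\varepsilon u$. Two $k$-cycles in general position in $\R^{2k}$ meet in an even number of points, so $B_0$ satisfies (2).

If $s$ and $s'$ are disjoint, the small translation does not affect whether their images meet. Thus $B_0(F,F')=\cro_g(F,F')$ when $F\cap F'=\emptyset$. Now suppose that $F\cap F'=\{v\}$, and write $\sigma=\sigma_v(F)$ and $\sigma'=\sigma_v(F')$. The only pair of $k$-simplices which are not disjoint is the pair of corners at $v$. It contributes to $B_0(F,F')$ exactly when the coefficients in
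$$
u=\sum_{e\in\sigma\cup\sigma'}c_ep_e
$$
are positive on $\sigma$ and negative on $\sigma'$. By \eqref{divdiff} with $n=2k$, this happens exactly when $\sigma'\prec\sigma$. Since $\cro_g$ is symmetric, $B_0(F,F')+B_0(F',F)=1$ if and only if $\sigma$ and $\sigma'$ interlace. In view of \eqref{meet}, $B_0$ satisfies (3).

Finally, let $B=B_0+\nu+\nu^T$, with $\nu$ as in Lemma~\ref{vk}. Then (1) holds. We have $\nu(z,\cdot)=0$ for every cycle $z$, so (2) is preserved. The added matrix is symmetric, so (3) is preserved.
\end{proof}

We come to the first inequality. In its proof the linear degree is used on the whole complex at once.

\begin{thm}[Subcomplexes of a cube]\label{cube}
If $K$ is an embeddable $k$-dimensional subcomplex of a cube $I^N$, then $f_k\le\frac{k+3}2f_{k-1}$. For no $k\ge1$ can the constant be lowered.
\end{thm}
\begin{proof}
Take $r=k$ and $E=\{1,\dots,N\}$, and identify each edge at a vertex $w$ with its direction. Then $L_w$ is a family of $k$-subsets of $E$. Let
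$$
S=\bigoplus_wS(L_w),\qquad s=\dim S .
$$
Summing \eqref{dimS} over the vertices gives
\begin{equation}\label{slow}
s\ge2^kf_k-(k+1)2^{k-1}f_{k-1}.
\end{equation}

Consider chains $c=(c_F)$, indexed by the $k$-cells, with $c_F\in U_F^0$. By \eqref{incl}, the boundary $(\partial c)_G=\sum_{F\supset G}c_F$ lies in $U_G^1$ for every $(k-1)$-cell $G$. For a vertex $w$ of a cell $F$ with set of directions $\sigma$, define $\omega^w_\sigma\in\K$ by
$$
\pi_w^0c_F=\omega^w_\sigma\theta_\sigma .
$$
By Lemma~\ref{corners}(1), the map $c\mapsto(\omega^w)_w$ is an isomorphism onto the space of all collections of forms $\omega^w$ with coefficients in $\K$ supported on $L_w$. If $G$ contains $w$ and has set of directions $\tau$, then
$$
\pi_w^1(\partial c)_G=\sum_{i\notin\tau}\omega^w_{\tau+i}\theta_{\tau+i}.
$$
Compare this with \eqref{stress}. By Lemma~\ref{corners}(2), all the $\omega^w$ are stresses if and only if $(\partial c)_G\in U_G^0$ for all $G$. We may therefore identify $S$ with the space of chains whose boundary has linear degree zero. The cycles form a subspace $Z$ of $S$. As $\dim U_G^0=2^{k-1}$, we have
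\begin{equation}\label{zlow}
\dim Z\ge s-2^{k-1}f_{k-1}.
\end{equation}

Let $B$ and $\lambda_w$ be as in Theorem~\ref{crossprop}, and let $c,c'\in Z$. The coordinates of $c$ and $c'$ in a basis of $\Lambda$ are cycles with coefficients in $\K$. Hence, by property (2),
\begin{equation}\label{zero}
\sum_{F,F'}B(F,F')\,\langle c_Fc'_{F'}\rangle=0 .
\end{equation}
By property (1), only cells with a common vertex $w$ contribute. For such cells, with sets of directions $\sigma$ and $\sigma'$, we have $c_Fc'_{F'}=(\gamma_wc_F)(\gamma_wc'_{F'})$. Both factors have degree at most $k$, so
$$
\langle c_Fc'_{F'}\rangle=[\sigma,\sigma']\,\omega^w_\sigma\,\omega'^{\,w}_{\sigma'} .
$$
This vanishes unless $\sigma$ and $\sigma'$ are disjoint, in which case $w$ is the only common vertex. Thus \eqref{zero} reads
$$
\sum_wM_{\lambda_w}(\omega^w,\omega'^{\,w})=0 .
$$
By Theorem~\ref{rankprop}, the left side is a nondegenerate bilinear form on $S$. It vanishes on $Z\times Z$, so $\dim Z\le s/2$. Now \eqref{zlow} gives $s\le2^kf_{k-1}$, and \eqref{slow} gives the stated inequality.

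For the optimality we use two known results. Joswig and Ziegler \cite{jz} construct, for each $N\ge2k+1$, a cubical $(2k+1)$-polytope whose boundary is isomorphic to a subcomplex of $I^N$ containing the whole $(k-1)$-skeleton of $I^N$. The boundary is a $2k$-sphere, so its $k$-skeleton embeds in $\R^{2k}$. Next, for any cubical $(2k+1)$-polytope define $h_0,\dots,h_{2k+1}$ by $h_0=2^{2k}$ and
$$
\sum_{i=0}^{2k}(h_i+h_{i+1})t^i=\sum_{j=0}^{2k}f_j(2t)^j(1-t)^{2k-j}.
$$
Adin \cite{adin} proved that $h_i=h_{2k+1-i}$; see also \cite[Section~2]{akn}. The equation $h_k=h_{k+1}$ is of the form
$$
2^kf_k=(k+3)2^{k-1}f_{k-1}+O(1+f_0+\dots+f_{k-2}),
$$
where the implied constant depends only on $k$. For the polytopes above, $f_j=2^{N-j}\binom Nj$ when $j<k$. Hence $f_k/f_{k-1}\to(k+3)/2$ as $N\to\infty$.
\end{proof}

In a general complex we have no elements $\gamma_v$. The splitting property lets us apply the linear degree in each link separately.

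\begin{thm}[Simple cells]\label{simple}
Let $K$ be a simple embeddable complex of dimension $k\ge2$ whose $k$-cells have at most $m$ vertices. Then $f_k\le m\,4^mf_{k-1}$.
\end{thm}
\begin{proof}
Let $B$ and $\lambda_v$ be as in Theorem~\ref{crossprop}, and take $r=k$. The $k$-cycles have codimension at most $f_{k-1}$ among the $k$-chains. By property (2), therefore,
\begin{equation}\label{rankB}
\rank B\le2f_{k-1}.
\end{equation}

We obtain a lower bound from a random submatrix. Color each vertex red or blue with equal probability, and mark it with probability $a=1/(2m-1)$, making all these choices independently. Call a $k$-cell \emph{red} if exactly one of its vertices is marked and all the others are red. Define \emph{blue} cells in the same way. A red cell and a blue cell can have only their marked vertex in common. By property (1), the submatrix of $B$ with red rows and blue columns is block diagonal, with one block $B_v$ for each marked vertex $v$. Thus
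\begin{equation}\label{blocks}
\rank B\ge\sum_{v\text{ marked}}\rank B_v .
\end{equation}

Fix $v$, and condition on the colors of its neighbors and on the event that $v$ is marked. Let $W\subset E_v$ be the set of edges leading to red neighbors. Let $\mathcal R$ and $\mathcal C$ be the sets of $k$-cells $F$ containing $v$ with $\sigma_v(F)\subset W$ and $\sigma_v(F)\subset E_v\setminus W$, respectively. They index the rows and the columns of $\lambda_v[W]$. The block $B_v$ consists of the rows which are red and the columns which are blue.

If a vertex of $F$ is a neighbor of $v$, then the edge joining them lies in $F$, because it meets $F$ in a face. So we have conditioned on the colors of exactly $k$ vertices of $F$. It follows that a cell of $\mathcal R$ is red, and a cell of $\mathcal C$ is blue, with probability at least
$$
q=(1-a)^{m-1}\,2^{-(m-1-k)} .
$$
By \eqref{meet}, a cell of $\mathcal R$ and a cell of $\mathcal C$ share only $v$. Hence the set of red rows is independent of the set of blue columns.

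Let $t=\rank\lambda_v[W]$, and choose $t$ linearly independent rows of $\lambda_v[W]$. The number $t'$ of these which are red has expectation at least $qt$. Given these red rows, choose $t'$ linearly independent columns of the submatrix they form. The expected number of blue ones among them is at least $qt'$. So the conditional expectation of $\rank B_v$ is at least $q^2\rank\lambda_v[W]$.

The set $W$ is uniformly distributed. By \eqref{rankB}, \eqref{blocks}, and Theorem~\ref{splitprop},
$$
2f_{k-1}\ge aq^24^{-k}\sum_v\dim S(L_v).
$$
We have $(1-a)^{2m-2}\ge1/e$, so $aq^24^{-k}\ge4^{1-m}/(2em)$. Consequently
$$
\sum_v\dim S(L_v)\le e\,m\,4^mf_{k-1}.
$$
On the other hand, each $k$-cell has at least $k+1$ vertices, and each of its facets has at most $m$. Summing \eqref{dimS} over the vertices gives
$$
\sum_v\dim S(L_v)\ge(k+1)f_k-(k+1)\,m\,f_{k-1}.
$$
Therefore $f_k\le\bigl(m+e\,m\,4^m/(k+1)\bigr)f_{k-1}$. For $k\ge2$ and $m\ge3$, the factor in parentheses is at most $m\,4^m$.
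\end{proof}

For simplicial complexes, Proposition~\ref{aniso} can be applied to the complex itself in place of its links.

\begin{thm}[Simplicial complexes]\label{simplicial}
If $K$ is an embeddable simplicial complex of dimension $k$, then $f_k\le(k+2)f_{k-1}$.
\end{thm}
\begin{proof}
Let $E$ be the set of vertices, let $r=k+1$, and let $L$ be the family of $k$-simplices. Let $g$ be the linear map which places the vertices, in order, on the curve $t\mapsto(t,\dots,t^{2k})$. It is generic. By \eqref{divdiff} with $n=2k+2$, the images of two disjoint $k$-simplices cross if and only if the simplices interlace. Let $\omega\in S(L)$. Using Lemma~\ref{vk}, and the fact that $[\sigma,\sigma']=0$ for intersecting simplices, we get
$$
Q(\omega)=\sum_{\sigma,\sigma'}\nu(\sigma,\sigma')[\sigma,\sigma']\,\omega_\sigma\omega_{\sigma'}
=\sum_{\tau,\sigma'}\mu(\tau,\sigma')\,\omega_{\sigma'}\Bigl\langle\theta_{\sigma'}\sum_{i\notin\tau}\omega_{\tau+i}\theta_{\tau+i}\Bigr\rangle .
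$$
This is zero by \eqref{stress}. Proposition~\ref{aniso} shows that $S(L)=0$, and the inequality follows from \eqref{dimS}.
\end{proof}

\section{Anisotropy on the space of stresses}\label{proofaniso}
It remains to prove Proposition~\ref{aniso}. We may assume that $\#E>2r$. The proof rests on two lemmas, the first of which shows that $Q$ is additive.

\begin{lemma}\label{additive}
If $\omega$ and $\omega'$ are stresses, then $Q(\omega+\omega')=Q(\omega)+Q(\omega')$.
\end{lemma}
\begin{proof}
For $r$-sets $\sigma$ and $\sigma'$, let $D(\sigma,\sigma')$ be the determinant of the matrix whose $(i,j)$ entry is $1$ if $\sigma_i<\sigma'_j$ and $0$ otherwise. Let $D^*(\sigma,\sigma')$ be the determinant of the matrix obtained by adding $1$ to every entry. The rows of each matrix have nested supports. Such a matrix is invertible only if its rows have $1,2,\dots,r$ nonzero entries in some order, and then its determinant is $1$. So, for disjoint sets, $D(\sigma,\sigma')=1$ if and only if $\sigma\prec\sigma'$, and $D^*(\sigma,\sigma')=1$ if and only if $\sigma'\prec\sigma$. It follows that
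\begin{equation}\label{polar}
Q(\omega+\omega')+Q(\omega)+Q(\omega')=\sum_{\sigma,\sigma'}(D+D^*)(\sigma,\sigma')\,[\sigma,\sigma']\,\omega_\sigma\omega'_{\sigma'} .
\end{equation}

Fix $\sigma'$, and expand $D^*$ by multilinearity in its columns. The terms with two columns of ones vanish. Hence $D+D^*$ is a sum of $r$ determinants, each obtained from $D$ by replacing one column with a column of ones. Expanding each of them along that column, we find
$$
(D+D^*)(\sigma,\sigma')=\sum_{i\in\sigma}\psi(\sigma\setminus\{i\})
$$
for all $\sigma$, where $\psi$ is a function on $(r-1)$-sets that depends only on $\sigma'$. By \eqref{stress}, $\sum_\sigma(D+D^*)(\sigma,\sigma')\,\omega_\sigma\theta_\sigma=0$. Therefore the right side of \eqref{polar} is zero.
\end{proof}

Fix a set $R\subset E$ with $r+1$ elements. For each $r$-set $\rho\subset E\setminus R$, the set $T=R\cup\rho$ has $2r+1$ elements. Define $X_j=\langle\theta_{T\setminus\{j\}}\rangle$ for $j\in T$, and $X_j=0$ for $j\notin T$. Set
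$$
\omega^\rho=\sum_\sigma\Bigl(\prod_{j\in\sigma}X_j\Bigr)dx_\sigma,\qquad P_\rho=\prod_{j\in T}X_j .
$$

\begin{lemma}\label{basis}
The forms $\omega^\rho$ are a basis of the space of all stresses, and $Q(\omega^\rho)=P_\rho$.
\end{lemma}
\begin{proof}
By Cramer's rule, $\sum_jX_j\theta_j=0$. Multiplying this by $\theta_\tau\prod_{j\in\tau}X_j$ gives \eqref{stress}, so $\omega^\rho$ is a stress. Among the sets $\sigma$ disjoint from $R$, its coefficient is nonzero only for $\sigma=\rho$. To see that these stresses form a basis, it thus suffices to show that a stress $\omega$ vanishes if $\omega_\sigma=0$ for all $\sigma$ disjoint from $R$.

We argue by induction on $\#(\sigma\cap R)$. Let $i\in\sigma\cap R$ and $\tau=\sigma\setminus\{i\}$. In \eqref{stress} for $\tau$, the terms $\omega_{\tau+j}$ with $j\notin R$ vanish by the inductive hypothesis. What remains is
$$
\sum_{j\in R\setminus\tau}\omega_{\tau+j}\,\theta_j\theta_\tau=0 .
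$$
Since $\#(R\cup\tau)\le2r$, the products $\theta_j\theta_\tau$ are linearly independent. Hence $\omega_\sigma=0$.

Each set $T\setminus\{j\}$ splits in exactly one way into sets $\sigma\prec\sigma'$. For this pair $[\sigma,\sigma']=X_j$, so its contribution to $Q(\omega^\rho)$ is $P_\rho$. No other pairs contribute, and the number $2r+1$ of choices for $j$ is odd.
\end{proof}

We can now complete the argument.

\begin{proof}[Proof of Proposition~\ref{aniso}]
Write the stress as $\omega=\sum_{\rho'}c_{\rho'}\omega^{\rho'}$, and choose $\rho$ with $c_\rho\ne0$. By the two lemmas,
$$
Q(\omega)=\sum_{\rho'}c_{\rho'}^2P_{\rho'} .
$$
List the elements of $R\cup\rho$ as $t_1,\dots,t_{2r+1}$, with those of $\rho$ in the even positions. This listing need not respect the order of $E$. Consider the differential operator
$$
\mathcal D=\prod_{i=1}^r\frac{\partial}{\partial\theta_{t_{2i},2i}}
$$
on $\K$. In characteristic two it commutes with multiplication by squares. If $\rho'\ne\rho$, then $P_{\rho'}$ involves none of the variables $\theta_{t,j}$ for some $t\in\rho$, and so $\mathcal DP_{\rho'}=0$. Thus
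$$
\mathcal DQ(\omega)=c_\rho^2\,\mathcal DP_\rho ,
$$
and it suffices to show that $\mathcal DP_\rho\ne0$.

Order the monomials lexicographically, with
$$
\theta_{t_1,1}>\dots>\theta_{t_1,2r}>\theta_{t_2,1}>\cdots .
$$
The leading monomial of the determinant $X_{t_j}$ is its diagonal term,
$$
\prod_{p<j}\theta_{t_p,p}\prod_{p>j}\theta_{t_p,p-1}.
$$
So the leading monomial of $P_\rho$ contains $\theta_{t_p,p}$ with exponent $2r+1-p$, which is odd when $p$ is even. Therefore $\mathcal D$ does not annihilate this monomial. Distinct monomials which are not annihilated have distinct images under $\mathcal D$, so no cancellation can occur. Hence $\mathcal DP_\rho\ne0$, and $Q(\omega)\ne0$.
\end{proof}

\end{document}
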